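\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newcommand{\BF}{{\mathbb{F}}}
\newcommand{\BQ}{{\mathbb{Q}}}
\newcommand{\BZ}{{\mathbb{Z}}}
\newcommand{\BC}{{\mathbb{C}}}
\newcommand{\OO}{{\mathcal{O}}}
\newcommand{\KK}{{\mathcal{K}}}
\newcommand{\FF}{{\mathcal{F}}}
\newcommand{\CC}{{\mathcal{C}}}
\newcommand{\fg}{{\mathfrak{g}}}
\newcommand{\gC}{\Gamma}
\newcommand{\gc}{\gamma}
\newcommand{\gS}{\Sigma}
\newcommand{\gs}{\sigma}
\newcommand{\gO}{\Omega}
\newcommand{\gep}{\epsilon}
\newcommand{\ga}{\alpha}
\newcommand{\gd}{\delta}
\newcommand{\hh}{\widehat{h}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\tr}{tr}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[prop]{Remark}
\numberwithin{equation}{section}

\begin{document}
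\title[Uniform growth, Tits alternative and the dimension]{The dependence on the dimension in uniform exponential growth and Tits alternative}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

We bound, in terms of the dimension $d$, the constants in Gelander's uniform growth theorem \cite{Ge} and in Breuillard's strong Tits alternative \cite{Br1} and height gap theorem \cite{Br2}. The bounds are polynomial in positive characteristic, and of the form $d^{d+o(d)}$ in general.

\section{Main statements}

Let $\gS$ be a finite subset of a group. Throughout we assume, at no cost, that $1\in\gS$. Write $h(\gS)=\lim\frac1n\log|\gS^n|$ for its entropy. Let $d^+(\gS)$ be the least $n$ such that $\gS^n$ contains two free generators of a free semigroup, and $d^\pm(\gS)$ the least $n$ such that $(\gS\cup\gS^{-1})^n$ contains two free generators of a free group. The letters $C,c$ denote positive absolute constants, and the constants implied by $O(\cdot)$ are absolute as well.

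\begin{thm}\label{thm:main}
Let $\BF$ be a field and let $\gS\subset\GL_d(\BF)$ be a finite set generating a group $\gC$ which is not virtually solvable. Then $d^+(\gS)\le m$ and $d^\pm(\gS)\le m$, and hence $h(\gS)\ge(\log 2)/m$, where
$$
 m=\begin{cases} Cd^{45}&\text{if }\mathrm{char}\,\BF>0,\\
 \big(Cd\sqrt{\log d}\,\big)^{d}&\text{if }\mathrm{char}\,\BF=0.\end{cases}
$$
One may take $m=Cd^{45}$ in characteristic $0$ too, provided that the Zariski closure of $\gC$ has semisimple identity component and some element of $\gC$ has transcendental trace.
\end{thm}

After the work of Eskin--Mozes--Oh \cite{EMO} and Breuillard--Gelander \cite{BG2} on a fixed group, the existence of a bound depending only on $d$ was proved in \cite{Ge} for $d^+$ and in \cite{Br1} for $d^\pm$. Neither paper gives a value for it. Theorem \ref{thm:main} goes further in two respects:
\begin{enumerate}
\item In positive characteristic the bound is polynomial, which is best possible apart from the exponent.
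\item In characteristic $0$ it is $e^{O(d\log d)}$. The only earlier estimate known to us concerns the height gap, on which \cite{Ge} and \cite{Br1} rest, and it is at least doubly exponential (see below).
\end{enumerate}

\begin{rem}
Some power of $d$ is needed in every characteristic. For $d^+$ this follows from a theorem of Sauer and Schesler \cite[Theorem D]{SS}: if $d$ is a large power of $2$, then $\SL_d(\BZ)$ and $\SL_d(\BF_p[t])$ have generating sets of entropy at most $d^{-1/5}$. For $d^\pm$, take a free group $F=\langle x,y\rangle\le\SL_2(\BF)$. In $F\wr\BZ/2n\le\GL_{4n}(\BF)$ consider the shift and the element with $x$ at position $0$ and $y$ at position $n$. They generate a non-virtually solvable group, but satisfy all relations of length less than $n$ of the metabelian group $\BZ\wr\BZ$. Hence $d^\pm\ge n/16$.
\end{rem}

By a \emph{global field} $K$ we mean a number field or a function field in one variable over an arbitrary field. Its places $v$ carry weights $n_v>0$ with $\sum_vn_v\log|x|_v=0$ for $x\in K^\times$. For a number field, $|\cdot|_v$ extends a usual absolute value of $\BQ$, and the weights above each place of $\BQ$ add up to $1$. Following \cite{Br2}, for $\gS\subset\GL_d(K)$ put
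$$
 r_v=r_v(\gS)=\lim_{n\to\infty}\tfrac1n\log\|\gS^n\|_v\ \ge 0,\qquad \hh(\gS)=\sum_vn_vr_v,
$$
where the norm of a set is the largest operator norm of its elements. For $\gS\subset\GL_d(\overline\BQ)$ the height $\hh(\gS)$ does not depend on the number field used.

\begin{thm}\label{thm:gap}
If a finite set $\gS\subset\GL_d(\overline\BQ)$ generates a non-virtually solvable group, then $\hh(\gS)\ge\big(Cd\sqrt{\log d}\,\big)^{-d}$.
\end{thm}

That some positive lower bound exists is Breuillard's theorem \cite{Br2}. Chen, Hurtado and Lee \cite{CHL} gave a second proof. Their bound is smaller than the reciprocal of the length of an almost law for $\mathrm{U}(d)$, and they estimate that length by about $10^{10^d}$.

The link between the two theorems is that, in a simple group, the height determines $d^\pm$ up to polynomial factors.

\begin{thm}\label{thm:equiv}
Let $G$ be an adjoint simple group of dimension $N$, viewed in its adjoint representation, and let $\gS\subset G(\overline\BQ)$ be a finite set generating a Zariski dense subgroup. Then
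$$
 \max\{d^+(\gS),d^\pm(\gS)\}\le CN^{22}\max\{1,1/\hh(\gS)\},\qquad d^\pm(\gS)\ge cN^{-7}/\hh(\gS).
$$
\end{thm}

\begin{rem}
Breuillard has asked whether the height gap is polynomial in $d$ (see \cite[\S4]{CHL}). We do not settle this. By Theorem \ref{thm:equiv} and the reductions of Section \ref{sec:fields}, a polynomial $m$ in characteristic $0$ is equivalent to a polynomial height gap for Zariski dense subgroups of simple groups.
\end{rem}

The earlier proofs use escape from subvarieties to construct a free pair, and then deduce non-amenability. We reverse the order. Non-amenability is proved first, with polynomials of degree $2$ only (Section \ref{sec:exp}). It yields fast escape in high degree (Section \ref{sec:escape}), and this makes ping-pong in an exterior power possible at polynomial cost (Section \ref{sec:free}). The idea of selecting a place by comparing heights is Breuillard's \cite{Br1}.

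%------------------------------------------------------------------

\section{Traces vs. Heights}

This section is devoted to Theorem \ref{thm:gap}. Let $\gO_v$ be an algebraic closure of the completion $K_v$. Put $\gep_v=1$ if $v$ is Archimedean. Otherwise put $\gep_v=0$ and let $\OO_v$ be the valuation ring of $\gO_v$. We use the Hermitian norm on $\gO_v^d$ in the first case and the sup norm in the second. Let $\Lambda_v(a)$ be the largest absolute value of an eigenvalue of $a$, so that $\Lambda_v(a)\le e^{jr_v}$ for $a\in\gS^j$. We quote two results.

\begin{lem}[{\cite[Lemma 1, Theorems 5 and 7]{Br3}}]\label{lem:jsr}
Let $\gS\subset\GL_d(\gO_v)$ be finite.

$(i)$ $\inf\{\|g\gS g^{-1}\|_v:g\in\GL_d(\gO_v)\}\le d^{\gep_v}e^{r_v}$.

$(ii)$ There are $1\le j\le 2d^3$ and $a\in\gS^j$ with $\log\Lambda_v(a)\ge j\big(r_v-\gep_v\log(2^8d^5)\big)$.
\end{lem}

Applied to the powers of $\gS$, part $(ii)$ gives the Berger--Wang formula
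\begin{equation}\label{eq:BW}
 r_v=\sup\{\tfrac1j\log\Lambda_v(a):j\ge1,\ a\in\gS^j\}.
\end{equation}

\begin{lem}[Shitov \cite{Shi}]\label{lem:shitov}
The algebra generated by a set of $D\times D$ matrices over a field is spanned by the words of length at most $2D\log_2D+4D$.
\end{lem}

Let $K$ be a number field, and suppose that $\gC=\langle\gS\rangle\le\GL_d(K)$ is not virtually solvable. For a prime $p$ put $\psi(g)=\tr(g^p)$, and let $\FF_p$ be the space of functions on $\gC$ spanned by the translates of $\psi$. Since $\psi$ is central, left and right translates are the same.

\begin{prop}\label{prop:frob}
There is a prime $p$ with $d<p=O(d^2\sqrt{\log d})$ and the following property. If $L\ge1$ and no non-zero element of $\FF_p$ vanishes on $\gS^L$, then $\hh(\gS)\ge 1/(2pL)$.
\end{prop}

As in Dobrowolski's work on Lehmer's problem \cite{Do}, we play a Frobenius congruence against the product formula. The non-vanishing that this requires comes from the next lemma.

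\begin{lem}\label{lem:rank}
For every prime $p$ we have $\dim\FF_p\ge(p+1)^2$.
\end{lem}

\begin{proof}
The dimension is the rank of the matrix $(\psi(gg'))_{g,g'\in\gC}$, which is unchanged when $\gC$ is replaced by its Zariski closure in $\GL_d(\BC)$. The closure receives a non-trivial algebraic homomorphism from $\SL_2(\BC)$. Let $l\ge1$ be the largest weight of $\SL_2$ on $\BC^d$. The pull-back of $\psi$ is a linear combination of irreducible characters, in which the one of highest weight $pl$ has non-zero coefficient. The span of its translates therefore contains all matrix coefficients of that representation, and these form a space of dimension $(pl+1)^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:frob}]
Put $q=\lceil\log d\rceil+1$ and $M=qd^2$, and choose a prime $p$ between $e^8d^2\sqrt q$ and twice that number. By the hypothesis, applied to the rows and then to the columns, the matrix $(\psi(gg'))_{g,g'\in\gS^L}$ has rank $\dim\FF_p\ge M$. So there are $g_i,g_j'\in\gS^L$ with
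$$
 \Delta=\det\big(\psi(g_ig_j')\big)_{1\le i,j\le M}\ne0.
$$
The entries have absolute value at most $d^{\gep_v}e^{2pLr_v}$. Hadamard's inequality, or the ultrametric one, gives
$$
 |\Delta|_v\le(d\sqrt M)^{M\gep_v}e^{2pLMr_v}.
$$

Now let $v$ lie above $p$, and take any $z\in\gO_v$ with $|z|_v>e^{r_v}$. By Lemma \ref{lem:jsr}$(i)$ we may conjugate so that $z^{-1}\gS\subset M_d(\OO_v)$. For $X,X'\in M_d(\OO_v)$ we have
$$
 \tr\big((XX')^p\big)\equiv(\tr XX')^p\equiv\sum_{a,b}X_{ab}^p\,(X'_{ba})^p\pmod{p\OO_v}.
$$
Hence $z^{-2pL}(\psi(g_ig_j'))=A+pA'$, with $A,A'$ integral and $A$ of rank at most $d^2$. Expand the determinant by multilinearity in the rows. A non-zero term uses at most $d^2$ rows of $A$, so it is divisible by $p^{M-d^2}$. Letting $|z|_v$ tend to $e^{r_v}$ we get
$$
 |\Delta|_v\le p^{-(M-d^2)}e^{2pLMr_v}.
$$
The product formula now yields
$$
 2pL\,\hh(\gS)\ge\Big(1-\frac1q\Big)\log p-\log(d^2\sqrt q)\ge 8\Big(1-\frac1q\Big)-\frac{\log(d^2\sqrt q)}{q}\ge1.\qedhere
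$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gap}]
Take $p$ as in Proposition \ref{prop:frob}. By Newton's identities,
$$
 \psi(g)=\sum_{j=1}^d(-1)^{j-1}j\,\tr(\wedge^jg)\,\tr(\mathrm{Sym}^{p-j}g).
$$
So every element of $\FF_p$ is a linear form in $\rho(g)$, where $\rho=\bigoplus_j\wedge^j\otimes\mathrm{Sym}^{p-j}$. The dimension of $\rho$ is
$$
 D\le2^d\binom{p+d}{d}\le\Big(\frac{4ep}{d}\Big)^d\le\big(Cd\sqrt{\log d}\,\big)^d.
$$
The algebra generated by $\rho(\gS)$ contains $\rho(\gC)$. By Lemma \ref{lem:shitov}, Proposition \ref{prop:frob} applies with $L=O(D\log D)$.
\end{proof}

%------------------------------------------------------------------

\section{Words vs. Compact subgroups}

From here until the end of Section \ref{sec:free}, $G$ is an adjoint simple Chevalley group of dimension $N$, embedded in $\SL(\fg)=\SL_N$ by means of a Chevalley basis. The field $K$ is global, and $\gS\subset G(K)$ generates a Zariski dense subgroup $\gC$. We call $\gS$ \emph{large} if $K$ is a function field and $\hh(\gS)>0$, or if $K$ is a number field and $\hh(\gS)\ge\log N$.

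Let $T$ be the standard maximal torus and $B,B^-$ the standard opposite Borel subgroups. Let $R_n$ be the space of functions on $G$ which are polynomials of degree at most $n$ in the entries of $g$ and $g^{-1}$. We say that such a function has degree at most $n$, and we extend scalars as needed. The space $R_n$ is invariant under left and right translations. Put $M(n)=\dim R_n$.

The big cell has $N$ coordinates: the parameters of the root subgroups, and the simple roots on $T$. In these coordinates each entry of $g^{\pm1}$ is a Laurent polynomial with all exponents in $[-6,6]$. Therefore
\begin{equation}\label{eq:hilb}
 M(n)\le(12n+1)^N,\qquad\text{and trivially}\qquad M(n)\le(2N^2+1)^n.
\end{equation}

For non-Archimedean $v$, put $\KK=G(\OO_v)$ and give $\fg$ the sup norm. For Archimedean $v$, let $\KK$ be the standard compact form and give $\fg$ the $\KK$-invariant Hermitian norm in which long root vectors have length $1$. In both cases $\KK$ acts by isometries and contains representatives of the Weyl group, and the weight spaces are orthogonal. We have the Iwasawa and Cartan decompositions
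$$
 G(\gO_v)=\KK B=B^-\KK=\KK T^+\KK,
$$
where $T^+$ is the set of $t$ with $|\ga(t)|_v\ge1$ for all positive roots $\ga$. In particular $\|g^{-1}\|_v=\|g\|_v$. For a regular function $f$ on $G^q$ put $\|f\|_v=\sup_{\KK^q}|f|_v$.

The result of this section says that if no polynomial vanishes on $\gS^L$, then at a well chosen place no polynomial of somewhat lower degree is very small on $\gS^L$.

\begin{thm}\label{thm:place}
Let $\gS$ be large, let $1\le s\le n$, and assume that no non-zero element of $R_n$ vanishes on $\gS^L$. Then there are a set $Y\subset\gS^L$ of size $M(n)$ and a place $v$ such that, after a conjugation in $G(\gO_v)$:

$(i)$ $r_v>0$ and $\log\|\gS\|_v+N\gep_v\le8Nr_v$.

$(ii)$ For all $q$, every function $f$ on $G^q$ with coefficients in $\gO_v$, of degree at most $s$ in each variable, satisfies
$$
 \max_{Y^q}|f|_v\ge e^{-q\Theta}\|f\|_v,\qquad\text{where}\quad\Theta=CNnL\frac{M(n)}{M(n-s)}\,r_v.
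$$
\end{thm}

Two local lemmas are needed. The first uses the projection argument of \cite{BG2} and \cite[\S5]{Ge}.

\begin{lem}\label{lem:position}
$\inf\{\log\|g\gS g^{-1}\|_v:g\in G(\gO_v)\}\le N(r_v+\gep_v\log N)$.
\end{lem}

\begin{proof}
Let $u>r_v+\gep_v\log N$. By Lemma \ref{lem:jsr}$(i)$ there are a finite extension $E$ of $K_v$, equal to $\BC$ in the Archimedean case, and $g\in\SL_N(E)$ with $\log\|g\gS g^{-1}\|_v\le u$. Let $X$ be the symmetric space or building of $\SL_N(E)$, with the base point $o$ given by our norm. We metrize it so that the distance from $o$ to $ao$ is the Euclidean length of the vector of logarithms of the singular values of $a$. A vector with $N$ coordinates, each at most $u$ and with sum $0$, has length at most $Nu$. So the elements of $\gS$ move $g^{-1}o$ by at most $Nu$.

The symmetric space or building $X_G$ of $G(E)$ is a closed convex $G(E)$-invariant subset of $X$ containing $o$. Over $\BC$ this holds because $G$ is self-adjoint. In the other case, send a point $y$ of the standard apartment to the norm $\max_\chi e^{-\chi(y)}\|z_\chi\|_v$, where $z_\chi$ are the weight components of $z\in\fg$. The stabilizer of $y$ is generated by its intersection with the normalizer of $T$ and by the root elements $x_\ga(b)$ with $|b|_v\le e^{\ga(y)}$ (see \cite[\S7]{BT}). These preserve the norm, since $x_\ga(b)=\sum b^jX_j$ with $X_j$ an integral matrix of weight $j\ga$. Hence the map extends equivariantly to $X_G$. Any two points lie in an apartment, so it is an isometric embedding for the metric $(\sum_\ga\ga(y)^2)^{1/2}$. Its image is complete and geodesic, hence closed and convex.

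As $X$ is CAT$(0)$, the nearest point projection to $X_G$ is $G(E)$-equivariant and does not increase distances. So some point of $X_G$ is moved by at most $Nu$. The norms of the form $\|g'\cdot\|_v$ with $g'\in G(\gO_v)$ account for a dense subset of $X_G$, because they include the rational points of all apartments. The lemma follows.
\end{proof}

\begin{lem}\label{lem:norms}
The supremum defining $\|f\|_v$ is attained. Moreover, for $n\ge1$:

$(i)$ If $f,f'$ are functions on $G^q$ of degree at most $n$ in each variable, then $\|f\|_v\|f'\|_v\le e^{O(qNn\gep_v)}\|ff'\|_v$.

$(ii)$ If $f\in R_n$ and $g\in G(\gO_v)$, then $|f(g)|_v\le e^{O(Nn\gep_v)}\|g\|_v^n\|f\|_v$.

$(iii)$ A monomial $\phi\in R_n$ in the entries of $g^{\pm1}$ has $\|\phi\|_v\le e^{O(Nn\gep_v)}$.
\end{lem}

\begin{proof}
Let $v$ be non-Archimedean. The Chevalley scheme is smooth with geometrically integral fibres, so $\KK$ maps onto the points of $G$ over the algebraically closed residue field. A non-zero $f$ can be scaled to be integral with non-zero reduction, and then $\|f\|_v=1$ is attained. A product of non-zero reductions is non-zero, which gives $(i)$.

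Let $v$ be Archimedean, and let $|f|,|f'|$ be maximal at $k,k'$. Some coset of a maximal torus of $\KK^q$ contains both points. On this coset $f$ and $f'$ are Laurent polynomials in at most $qN$ variables, with exponents in $[-6n,6n]$. The sup norm of such a polynomial is at most $2^{12qNn}$ times its Mahler measure. The Mahler measure is multiplicative and bounded by the sup norm, which gives $(i)$.

For $(ii)$ write $g=k_1tk_2$. As a function on $T$, $f(k_1\,\cdot\,k_2)$ is a combination of at most $(12n+1)^N$ characters, each a sum of at most $n$ roots. Its coefficients are bounded by its supremum on $T\cap\KK$, hence by $\|f\|_v$.

Only the Archimedean case of $(iii)$ needs an argument. The Gram matrix of the Chevalley basis is integral and positive definite. Each row has at most four non-zero entries, of size at most $6$. So its eigenvalues lie in $[24^{-N},24]$, and the entries of an element of $\KK$ are at most $24^N$.
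\end{proof}

The following proof uses an interpolation determinant, in the spirit of \cite{La}.

\begin{proof}[Proof of Theorem \ref{thm:place}]
Write $M=M(n)$ and $M'=M(n-s)$. Choose a basis $\phi_1,\dots,\phi_M$ of $R_n$ consisting of monomials. By the assumption there is $Y=\{y_1,\dots,y_M\}\subset\gS^L$ with
$$
 \Delta=\det(\phi_i(y_j))\in K^\times.
$$
Since $G$ has no characters, it acts on $R_n$ with determinant $1$. So $\Delta$ does not change when $Y$ is conjugated in $G(\gO_v)$, and we may use a different conjugate of $\gS$ at each place.

At almost all places $\gS\subset\KK$ and we leave it alone. At the others we come very close to the infimum in Lemma \ref{lem:position}. Put $\lambda_v=\log\|\gS\|_v+N\gep_v$ for these conjugates. Since $\gS$ is large,
\begin{equation}\label{eq:lambda}
 \sum_vn_v\lambda_v\le4N\hh(\gS).
\end{equation}

Fix $v$, and let $f\in R_s$ have $\|f\|_v=1$. We claim that, for an absolute $C_0$,
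\begin{equation}\label{eq:det}
 |\Delta|_v\le\big(\max_Y|f|_v\big)^{M'}e^{C_0nLM\lambda_v}.
\end{equation}
Take a complete flag $W_1\subset\dots\subset W_M=R_n$ with $W_{M'}=fR_{n-s}$. Inductively, choose a non-zero $\psi_i\in W_i$ vanishing at $k_1,\dots,k_{i-1}$, let $k_i\in\KK$ be a point where $|\psi_i|_v$ is maximal, and scale so that $\psi_i(k_i)=1$. The matrix $(\psi_i(k_j))$ is unitriangular, and so
$$
 \Delta=\det(\phi_i(k_j))\cdot\det(\psi_i(y_j)).
$$
By Lemma \ref{lem:norms}, all entries of both matrices are at most $e^{O(nL\lambda_v)}$. For $i\le M'$ we have $\psi_i=ff_i$ with $\|f_i\|_v\le e^{O(n\lambda_v)}$, and hence $|\psi_i(y_j)|_v\le e^{O(nL\lambda_v)}\max_Y|f|_v$. Finally $(M!)^{\gep_v}\le e^{O(nM\lambda_v)}$ by \eqref{eq:hilb}. This proves \eqref{eq:det}.

Put $\gd_v=\lambda_v-(C_0nLM)^{-1}\log|\Delta|_v$. The case $f=1$ of \eqref{eq:det} shows that $\gd_v\ge0$. By the product formula and \eqref{eq:lambda},
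$$
 \sum_vn_v(\lambda_v+\gd_v)\le8N\sum_vn_vr_v.
$$
The right side is positive. So there is a place with $r_v>0$ and $\lambda_v+\gd_v\le8Nr_v$. At this place $(i)$ holds, and \eqref{eq:det} gives $(ii)$ for $q=1$. For general $q$, start from a point of $\KK^q$ where $|f|_v$ is maximal and move its coordinates into $Y$ one at a time.
\end{proof}

%------------------------------------------------------------------

\section{Lower bound on the expansion}\label{sec:exp}

For a finitely supported probability measure $\nu$ on a $\gC$-set $X$, put
$$
 \eta(\nu)=\max_{\gs\in\gS}\sup_{A\subset X}|\nu(\gs A)-\nu(A)|,\qquad\kappa(\gS,X)=\inf_\nu\eta(\nu).
$$
A word of length $l$ in $\gS^{\pm1}$ changes the measure of a set by at most $l\eta(\nu)$. Taking $\nu$ uniform, we see that every finite $A\subset X$ satisfies $|\gs A\setminus A|\ge\kappa(\gS,X)|A|$ for some $\gs\in\gS$.

\begin{thm}\label{thm:exp}
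If $\gS$ is large, then $\kappa(\gS,\gC)\ge cN^{-13}$.
\end{thm}

Non-amenability of linear groups was proved without free subgroups by Shalom \cite{Sha}, using Furstenberg's lemma, and uniformly by Becker and Breuillard \cite{BB}. As in \cite{BB}, we need no proximal element. Two eigenvalues of different size will do.

Let $\theta$ be the highest root, $e_\theta$ its root vector and $e_\theta^*$ the corresponding coordinate form.

\begin{lem}\label{lem:forms}
For every $a\in G(\gO_v)$ there are linear forms $\xi^\pm\in e_\theta^*\circ\KK$ with $\xi^\pm\circ a=z_\pm\xi^\pm$, where $|z_\pm|_v=\Lambda_v(a)^{\pm1}$.
\end{lem}

\begin{proof}
The semisimple part of $a$ is conjugate to some $t\in T^+$, and then $|\theta(t)|_v=\Lambda_v(a)$. After this conjugation the unipotent part lies in the connected centralizer of $t$, which meets $B^-$ in a Borel subgroup. So some conjugate of $a$ lies in $B^-$ and has diagonal part $t$. Since $G=B^-\KK$, we may take the conjugating element $k$ in $\KK$. The group $B^-$ acts on $e_\theta^*$ through $\theta$, so $\xi^+=e_\theta^*\circ k$ is as required. For $\xi^-$ choose $t$ with $t^{-1}\in T^+$ instead.
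\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exp}]
The subspace of $R_2$ vanishing on $\gS^j$ decreases strictly with $j$ until it is invariant under translation by $\gC$, and then it is zero. So Theorem \ref{thm:place} applies with $s=n=2$ and $L=M(2)=O(N^4)$. It gives $v$ and $Y$ with $|Y|=O(N^4)$ and $\Theta=O(N^9r_v)$.

We have $\gep_v\le8r_v$. Apply Lemma \ref{lem:jsr}$(ii)$ to $\gS^i$ with $i=\lceil16\log(2^8N^5)\rceil$. We get $1\le j=O(N^4)$ and $a\in\gS^j$ with $\log\Lambda_v(a)\ge jr_v/2$. Take $\xi^\pm$ from Lemma \ref{lem:forms} and put $\phi^\pm(g)=\xi^\pm(ge_\theta)$.

Let $\gc\in\gC$. Since $G=\KK B$, both functions $g\mapsto\phi^\pm(g\gc)$ have norm $\|\gc e_\theta\|_v$. By Lemma \ref{lem:norms}$(i)$ and Theorem \ref{thm:place}$(ii)$, some $y\in Y$ satisfies
$$
 |\phi^+(y\gc)\,\phi^-(y\gc)|_v\ge e^{-O(N^9r_v)}\|\gc e_\theta\|_v^2.
$$
Each of the two factors is at most $e^{8NLr_v}\|\gc e_\theta\|_v$. So there is $\Theta'=O(N^9r_v)$, independent of $\gc$, such that $\gC=Y^{-1}Q$, where
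$$
 Q=\{\gc\in\gC:\phi^\pm(\gc)\ne0,\ e^{-\Theta'}\le|\phi^+(\gc)/\phi^-(\gc)|_v\le e^{\Theta'}\}.
$$

Now $Q$ is contained in
$$
 P=\{\gc\in\gC:\phi^+(\gc)\ne0,\ |\phi^+(\gc)|_v\ge e^{-\Theta'}|\phi^-(\gc)|_v\}.
$$
Some power $a'$ of $a$ lies in $\gS^l$ with $l=O(N^9)$ and has $\Lambda_v(a')>e^{\Theta'}$. It maps $P$ into $P\setminus Q$. Hence every $\nu$ satisfies $\nu(Q)\le\nu(P)-\nu(a'P)\le l\eta(\nu)$, and
$$
 1\le\sum_{y\in Y}\nu(y^{-1}Q)\le|Y|(l+L)\eta(\nu)=O(N^{13})\,\eta(\nu).\qedhere
$$
\end{proof}

%------------------------------------------------------------------

\section{Escape from hypersurfaces}\label{sec:escape}

Here we work over an algebraic closure of $K$, and $\gS$ need not be large.

\begin{thm}\label{thm:escape}
Suppose that $\kappa=\kappa(\gS,\gC)>0$, and let $n\ge1$. Then no non-zero element of $R_n$ vanishes on $\gS^L$, for some $L=O(\kappa^{-1}N^4\log(Nn))$.
\end{thm}

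Escape in $O_N(\log n)$ steps is due to Becker and Breuillard \cite{BB}, who derive it from a uniform spectral gap on the spaces $G/H$. We need polynomial dependence on $N$. The next lemma provides it, by deducing the gap on $G/H$ from the gap on $\gC$.

\begin{lem}\label{lem:tuples}
For every proper closed subgroup $H$ of $G$ we have $\kappa(\gS,G/H)\ge\kappa(\gS,\gC)/(8N^2)$.
\end{lem}

\begin{proof}
Let $\nu$ be a finitely supported probability measure on $G/H$, and put $\eta=\eta(\nu)$. We may assume that $\eta\le1/(2N^2)$.

Let $J\ne1$ be a closed connected subgroup, and let $A\subset G/H$ be the set of points not fixed by $J$. We claim that $\nu(A)\ge1/(2N)$. The group generated by the conjugates $gJg^{-1}$, $g\in\gS^i$, is closed and connected. Its dimension increases with $i$ until it is normalized by $\gC$, and then it equals $G$. Choosing conjugates which increase the dimension one after another, we find $g_1,\dots,g_N\in\gS^N$ such that the groups $g_iJg_i^{-1}$ generate $G$. Since $G$ has no fixed point, the sets $g_iA$ cover $G/H$. Thus $1\le N(\nu(A)+N\eta)$, which proves the claim.

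Sample independent points with law $\nu$. Apply the claim to the identity component of the common stabilizer of the points sampled so far. As long as this stabilizer is infinite, the next point lowers its dimension with probability at least $1/(2N)$. So the expected number of points needed to make it finite is at most $2N^2$.

Put $q=4N^2$, and let $X_0\subset(G/H)^q$ be the invariant set of tuples with finite stabilizer. By Markov's inequality $\nu^{\otimes q}(X_0)\ge1/2$. As $\eta(\nu^{\otimes q})\le q\eta$, the normalized restriction $\nu_0$ of $\nu^{\otimes q}$ to $X_0$ has $\eta(\nu_0)\le2q\eta$.

Choose a base point $x_0$ in each $\gC$-orbit in $X_0$. To a point $x$ of that orbit attach the uniform measure on the finite set $\{\gc\in\gC:\gc x_0=x\}$. This assignment is equivariant. Averaging it over $\nu_0$ gives a measure $\nu_1$ on $\gC$ with $\eta(\nu_1)\le\eta(\nu_0)\le8N^2\eta$.
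\end{proof}

The rest is a zero estimate of the kind introduced by Masser and W\"ustholz \cite{MW}. We use B\'ezout's inequality in the following form \cite[Proposition 2.3]{HS}. In an irreducible affine variety of dimension $N$ and degree $D$, the common zero set of a family of polynomials of degree at most $n$ has at most $Dn^N$ irreducible components.

\begin{proof}[Proof of Theorem \ref{thm:escape}]
Embed $G$ in affine space by the entries of $g^{\pm1}$. Its Hilbert function is $M(n)$, so by \eqref{eq:hilb} its degree is at most $12^NN!\le(12N)^N$. Let $l$ be the least integer with
$$
 \big(1+\kappa/(8N^2)\big)^l>(12Nn)^N,
$$
and put $L=Nl$. For $0\le j\le N$, let $Z_j\subset G$ be the common zero set of the elements of $R_n$ which vanish on $\gS^{jl}$. Then $1\in Z_0$ and $\gS^lZ_j\subset Z_{j+1}$.

If the theorem fails for this $L$, then $\dim Z_N<N$, so $\dim Z_j=\dim Z_{j+1}$ for some $j$. Let $Z$ be a component of $Z_j$ of maximal dimension. All the translates $gZ$, $g\in\gS^l$, are components of $Z_{j+1}$, so there are at most $(12Nn)^N$ of them. On the other hand, the stabilizer of $Z$ is a proper closed subgroup. By Lemma \ref{lem:tuples} the number of translates is at least $(1+\kappa/(8N^2))^l$, a contradiction.
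\end{proof}

%------------------------------------------------------------------

\section{Free pairs in simple groups}\label{sec:free}

We prove the following statement, and then deduce Theorem \ref{thm:equiv}.

\begin{thm}\label{thm:free}
If $\gS$ is large, then $d^+(\gS)$ and $d^\pm(\gS)$ are $O(N^{21}\log^2N)$.
\end{thm}

The dynamics is that of Tits \cite{Ti}. As in \cite{BG1}, contraction is read off from the Cartan decomposition, and elements of the form $aba^{-1}$ serve to handle inverses. We drop the subscript $v$ from norms and absolute values.

\begin{lem}\label{lem:contract}
Let $a\in G(\gO_v)$ with $\|a\|>1$. There are a $G$-submodule $U$ of an exterior power of $\fg$, a unit vector $x\in U$ and linear forms $\xi,\xi'$ of norm $1$ on $U$ such that:

$(i)$ Some scalar multiple of $a|_U$ differs from the map $u\mapsto\xi(u)x$ by an operator of norm at most $\|a\|^{-1/N}$.

$(ii)$ $\xi'(x)=0$, and $\max_{k\in\KK}|\xi(kx)|=\max_{k\in\KK}|\xi'(kx)|=1$.

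$(iii)$ $\max_{k,k'\in\KK}|\xi(ka^{-1}k'x)|=\|a^{-1}\|_U$, the norm of $a^{-1}$ on $U$.
\end{lem}

\begin{proof}
Write $a=k_1tk_2$ with $t\in T^+$. The absolute values of the eigenvalues of $t$ include $1$ and $\|a\|$. So there is $\omega\ge1$ such that all those which exceed $\omega$ are at least $\|a\|^{1/N}\omega$, and $\Psi=\{\ga:|\ga(t)|>\omega\}$ is non-empty.

The set $\Psi$ consists of positive roots, and the sum of their root spaces is $B$-invariant. Hence the normalized wedge product $x_0$ of their root vectors is a $B$-eigenvector, of weight $\mu=\sum_{\ga\in\Psi}\ga$. Let $U$ be the span of $Gx_0$, and let $w\in\KK$ represent the longest element $w_0$ of the Weyl group. Let $\xi_0,\xi_0'$ be the coordinate forms of $x_0$ and $wx_0$, whose weights are different. Put
$$
 x=k_1x_0,\qquad\xi=\xi_0\circ k_2,\qquad\xi'=\xi_0'\circ k_1^{-1}.
$$

On the exterior power, $t$ is diagonal with eigenvalue $\mu(t)$ on $x_0$, and its other eigenvalues are smaller by a factor of at least $\|a\|^{1/N}$. This gives $(i)$, and $(ii)$ is clear. All weights of $U$ lie between $w_0\mu$ and $\mu$ in the dominance order. Therefore $\|a^{-1}\|_U=|(w_0\mu)(t)|^{-1}=|\xi_0(w^{-1}t^{-1}wx_0)|$, which gives $(iii)$.
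\end{proof}

For $0<\rho\le1/2$, let $\CC_\rho$ be the set of non-zero multiples of the vectors $x+y$ with $y\in U$ and $\|y\|\le\rho$.

\begin{lem}\label{lem:cone}
Let $0<\gd\le1$ and $\rho=\gd/10$, and assume that $\|a\|^{-1/N}\le\gd^2/400$. Then $\CC_{\rho/10}\subsetneq\CC_\rho$, and for $g\in G(\gO_v)$:

$(i)$ If $|\xi(gx)|\ge\gd\|g\|_U$, then $ag\,\CC_\rho\subset\CC_{\rho/10}$.

$(ii)$ If $|\xi'(gx)|\ge\gd\|g\|_U$, then $g\,\CC_\rho\cap\CC_\rho=\emptyset$.
\end{lem}

\begin{proof}
On any $\CC_{\rho'}$ the ratio $|\xi'(u)|/\|u\|$ is at most $2\rho'$. Since the value group is dense, there is $y$ with $\rho/2\le|\xi'(y)|=\|y\|\le\rho$. At $x+y$ the ratio is at least $\rho/4$, so $x+y\in\CC_\rho\setminus\CC_{\rho/10}$.

Now let $u=g(x+y)$ with any $\|y\|\le\rho$, so that $\|u\|\le2\|g\|_U$. In case $(i)$ we get $|\xi(u)|\ge\gd\|u\|/4$. By Lemma \ref{lem:contract}$(i)$, $au$ is a multiple of $x+y'$ with $\|y'\|\le(4/\gd)\|a\|^{-1/N}\le\rho/10$. In case $(ii)$ we get $|\xi'(u)|/\|u\|\ge\gd/4>2\rho$.
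\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Put $s=12N$. If $M(js)>2M((j-1)s)$ for all $1\le j\le J$, then $2^J\le(12Js+1)^N$ by \eqref{eq:hilb}, so $J=O(N\log N)$. Hence there is $n$ with $s\le n=O(N^2\log N)$ and $M(n)\le2M(n-s)$. By Theorems \ref{thm:exp} and \ref{thm:escape}, Theorem \ref{thm:place} applies with $L=O(N^{17}\log N)$. Take the resulting $v$ and $Y$, and put
$$
 \tau=N^{20}(\log N)^2\,r_v,
$$
so that $\Theta=O(\tau)$. In the Archimedean case $r_v\ge1/8$. In the other case we arrange this by replacing the absolute value by a power of itself. Thus $\tau\ge1$. Theorem \ref{thm:place} and Lemma \ref{lem:norms}$(i)$ give:

\begin{itemize}
\item[(A)] The elements of $Y^{\pm1}$ have norm at most $e^{O(\tau)}$ on every exterior power of $\fg$.
\item[(B)] Given at most $12$ functions $f_i$ on $G^5$, of degree at most $N$ in each variable, there is a point of $Y^5$ where $\prod|f_i|\ge e^{-O(\tau)}\prod\|f_i\|$.
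\end{itemize}

Let $\gd=e^{-C_1\tau}$, where $C_1$ is large in terms of the constants in (A) and (B). Since $\|\gS^l\|\ge e^{lr_v}$ for all $l$, there is $a\in\gS^l$, with $l=O(N^{21}\log^2N)$, which satisfies the assumption of Lemma \ref{lem:cone}. Take $U,x,\xi,\xi'$ from Lemma \ref{lem:contract}. The matrix coefficients of $U$ have degree at most $N$.

\medskip
\emph{A free semigroup.} The three functions
$$
 \xi(b_1x),\qquad\xi(b_2x),\qquad\xi'(b_1^{-1}b_2x)
$$
of $(b_1,b_2)$ have norm $1$. By (A) and (B) there are $b_1,b_2\in Y$ at which each of them has absolute value at least $e^{-O(\tau)}$. So Lemma \ref{lem:cone}$(i)$ applies to $b_1$ and $b_2$, and Lemma \ref{lem:cone}$(ii)$ applies to $b_1^{-1}b_2$. The sets $b_1\CC_\rho$ and $b_2\CC_\rho$ are therefore disjoint, and $b_ia$ maps their union into $b_i\CC_\rho$. Hence $b_1a,b_2a\in\gS^{L+l}$ freely generate a free semigroup.

\medskip
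\emph{A free group.} For new variables $b_0,\dots,b_4$ consider
$$
 g_1=b_1\,ab_0a^{-1}\,b_2,\qquad g_2=b_3\,ab_0a^{-1}\,b_4.
$$
Each of the four letters $u=g_1,g_1^{-1},g_2,g_2^{-1}$ has the form $p_u\,ac_ua^{-1}\,q_u$, where $c_u=b_0^{\pm1}$ and, respectively,
$$
 (p_u,q_u)=(b_1,b_2),\ (b_2^{-1},b_1^{-1}),\ (b_3,b_4),\ (b_4^{-1},b_3^{-1}).
$$
For each of the $12$ pairs of letters with $u'\ne u^{-1}$, put $g_{u,u'}=c_ua^{-1}q_up_{u'}$.

The factors $c_u,q_u,p_{u'}$ involve three different variables. So by Lemma \ref{lem:contract}$(iii)$ the function $\xi(g_{u,u'}x)$ on $G^5$ has norm $\|a^{-1}\|_U$. On $Y^5$ we have $\|g_{u,u'}\|_U\le e^{O(\tau)}\|a^{-1}\|_U$ by (A). By (B) we can therefore choose $b_0,\dots,b_4\in Y$ so that
$$
 |\xi(g_{u,u'}x)|\ge\gd\|g_{u,u'}\|_U\quad\text{for all $12$ pairs}.
$$
A non-empty cyclically reduced word $u_1\cdots u_j$ is conjugate to
$$
 (ag_{u_1,u_2})(ag_{u_2,u_3})\cdots(ag_{u_j,u_1}).
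$$
By Lemma \ref{lem:cone} this element maps $\CC_\rho$ into a proper subset, so it is not the identity. Thus $g_1,g_2$ freely generate a free group, and their length is at most $2l+3L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equiv}]
By Theorem \ref{thm:gap}, $\hh(\gS)>0$. Since $\hh(\gS^j)=j\hh(\gS)$, the set $\gS^j$ is large for $j=\lceil(\log N)/\hh(\gS)\rceil$. Theorem \ref{thm:free} gives the upper bound.

For the lower bound, let $g_1,g_2$ be free generators of length at most $l=d^\pm(\gS)$. The group they generate acts freely on $\gC$. Sorting the elements of each orbit by their first letter, we get four disjoint sets $W_i^\pm\subset\gC$ with $\gC=W_i^+\cup g_iW_i^-$ for $i=1,2$. Hence $2\le1+2l\eta(\nu)$ for every $\nu$, that is, $\kappa(\gS,\gC)\ge1/(2l)$.

Let $p$ be the prime of Proposition \ref{prop:frob} in dimension $N$. As $\FF_p\subset R_p$, Theorem \ref{thm:escape} lets us apply that proposition with $L=O(lN^4\log N)$. It gives $\hh(\gS)\ge c/(lN^7)$.
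\end{proof}

%------------------------------------------------------------------

\section{Linear groups over arbitrary fields}\label{sec:fields}

It remains to deduce Theorem \ref{thm:main}. We may assume that $\BF$ is algebraically closed. The reductions are of a standard kind (cf. \cite{BG2,Ge}), but we must keep track of their cost.

\begin{lem}\label{lem:simple}
Let $\gS$ and $\gC$ be as in Theorem \ref{thm:main}, and let $H$ be the Zariski closure of $\gC$. Let $G$ be any simple factor of the adjoint group of $H^\circ/\mathrm{Rad}(H^\circ)$. Then the projection $\gC\cap H^\circ\to G$ extends to a homomorphism $\pi:\gC_1\to G$ with Zariski dense image, where $\gC_1\le\gC$ is generated by $\gS^{12d}\cap\gC_1$.
\end{lem}

\begin{proof}
The group $\gC$ permutes the simple factors, of which there are at most $d$, and $G$ has at most $6$ outer automorphisms. So the subgroup $\gC_1$ which preserves $G$ and acts on it by inner automorphisms has index $i\le6d$. This action defines $\pi$.

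The elements of $\gS$ permute the finite set $\gC/\gC_1$. So for each coset $z$ there are $u_z,u_z'\in\gS^{i-1}$ taking the trivial coset to $z$ and back, both equal to $1$ for the trivial coset. The group $\gC_1$ is generated by the Schreier elements
$$
 u_{\gs z}^{-1}\gs u_z=(u_{\gs z}'u_{\gs z})^{-1}(u_{\gs z}'\gs u_z),
$$
and both brackets lie in $\gS^{2i}\cap\gC_1$.
\end{proof}

\begin{lem}\label{lem:field}
Let $\gS\subset G(\BF)$ be a finite set generating a Zariski dense subgroup $\gC$ of an adjoint simple group.

$(i)$ Suppose that some element of $\gC$ has an eigenvalue on $\fg$ which is transcendental over the prime field. Then $\gS$ is a large subset of $G(K)$ for some function field $K$. This is always the case in positive characteristic.

$(ii)$ Otherwise $\gC$ is isomorphic to a Zariski dense subgroup of $G(\overline\BQ)$.
\end{lem}

\begin{proof}
$(i)$ Let $K$ be the field generated by the entries of $\gS$. Some coefficient $t$ of the characteristic polynomial of some $\gc\in\gC$ is transcendental. Complete $t$ to a transcendence basis of $K$, and view $K$ as a function field in one variable over the field generated by the other members of the basis. At a pole $v$ of $t$ we have $\Lambda_v(\gc)>1$. If $\gc$ has length $l$ in $\gS^{\pm1}$, then $\log\Lambda_v(\gc)\le lNr_v$ by Lemma \ref{lem:position}. So $\hh(\gS)>0$.

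In positive characteristic, if all eigenvalues were algebraic, $\gC$ would be a finitely generated torsion linear group. By Schur's theorem it would be finite, and so not Zariski dense.

$(ii)$ The $\overline\BQ$-algebra generated by the entries of $\gS$ has a $\overline\BQ$-algebra homomorphism onto $\overline\BQ$. This induces a homomorphism $\gC\to G(\overline\BQ)$ which preserves traces. Since $\fg$ is irreducible, the new representation of $\gC$ is conjugate to the old one in $\GL_N(\BF)$. So it is faithful, and the closure of its image has dimension $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Since $\gC$ is not virtually solvable, a factor $G$ as in Lemma \ref{lem:simple} exists, and $N\le d^2$. Put $\gS_1=\pi(\gS^{12d}\cap\gC_1)$. Free generators lift to free generators, so $d^+(\gS)\le12d\cdot d^+(\gS_1)$, and likewise for $d^\pm$. If $\gS_1$ falls under Lemma \ref{lem:field}$(i)$, then Theorem \ref{thm:free} gives $m=Cd^{45}$. This settles the case of positive characteristic.

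Suppose that $H^\circ$ is semisimple and some trace is transcendental. Passing to a power, we find an element of $\gC\cap H^\circ$ with a transcendental eigenvalue. Every weight has a non-zero multiple in the root lattice, so some root is transcendental on the semisimple part of this element. Taking for $G$ the factor to which that root belongs, we are again in case $(i)$.

In case $(ii)$ we may assume that $\gS_1\subset G(\overline\BQ)$. By the Levi decomposition, the simply connected cover of $G$ has a non-trivial irreducible representation $W$ of dimension at most $d$. Lift $\gS_1$ to the cover, and let $\gS_2$ be its image in $\SL(W)$. Any two weights of $W$ are joined by a chain of fewer than $d$ roots, and the sum of all the weights is zero. Hence $\Lambda_v(g|_W)\le\Lambda_v(g|_\fg)^d$ for every $g$ and $v$. By \eqref{eq:BW} and Theorem \ref{thm:gap},
$$
 \hh(\gS_1)\ge\hh(\gS_2)/d\ge d^{-1}\big(Cd\sqrt{\log d}\,\big)^{-d}.
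$$
Now apply Theorem \ref{thm:equiv}, and enlarge $C$ to absorb the polynomial factors.
\end{proof}

Lemma \ref{lem:field}$(i)$, Theorem \ref{thm:exp} and Lemma \ref{lem:tuples} also give a polynomial form of the uniform expansion of \cite{BB}, for simple groups in positive characteristic:

\begin{cor}
Let $G$ be an adjoint simple group of dimension $N$ over an algebraically closed field of positive characteristic, and let $H$ be a proper closed subgroup. If a finite set $\gS$ generates a Zariski dense subgroup of $G$, then for every finite $A\subset G/H$ there is $\gs\in\gS$ with
$$
 |\gs A\setminus A|\ge cN^{-15}|A|.
$$
\end{cor}

\end{document}
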